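\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\Law}{\mathrm{Law}}

\title{Sharp Lower Bounds for Relaxed Locally Decodable Codes\\ via Path Inspections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal length exponent of constant-query relaxed locally decodable codes (RLDCs) over large alphabets. For every query complexity $q\ge2$ and soundness probability $\sigma\in(0,1)$, we give an explicit integer $t$ such that every RLDC $C\colon\{0,1\}^k\to\Sigma^n$, adaptive or not, has $n=\Omega(k^{1+1/t}/\log^{2+1/t}|\Sigma|)$. We construct codes that meet this bound within a factor $k^{\eps}$ using symbols of polylogarithmically many bits. For binary codes with non-adaptive decoders we further prove $n=\widetilde\Omega(k^{1+2\sigma/(q-1)})$. Both lower bounds improve the exponent $1+1/\lceil q/\sigma\rceil$ of Goldberg, Gur, and Saraogi.

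The exact exponent comes from a covering game on a path. The binary bound comes from replacing random samples of the codeword with quantum measurements.
\end{abstract}

\section{Introduction}

Ben-Sasson, Goldreich, Harsha, Sudan, and Vadhan (BGHSV) \cite{BGHSV06} found that local decoding is possible with nearly linear block length if the decoder may give up on corrupted inputs. Codes with such decoders are called relaxed locally decodable codes (RLDCs).

In a $(q,\delta,\sigma)$-RLDC $C\colon\{0,1\}^k\to\Sigma^n$, a randomized decoder $D$ receives $i\in[k]$ and makes at most $q$ queries, possibly adaptively, to a word $w\in\Sigma^n$. Two conditions must hold for every message $x$.
\begin{enumerate}
\item \emph{Completeness:} on $w=C(x)$, the output is always $x_i$.
\item \emph{Soundness:} if $w$ and $C(x)$ differ in at most $\delta n$ places, the output lies in $\{x_i,\bot\}$ with probability at least $\sigma$.
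\end{enumerate}
In a \emph{two-sided} RLDC we assume $\sigma>1/2$ and require completeness only with probability at least $\sigma$.

For $\sigma=2/3$, the BGHSV codes have length $k^{1+O(1/q)}$ (see \cite{Goldreich24}). Goldberg, Gur, and Saraogi \cite{GGS25} showed that this has the right form: for constant $q,\delta,\sigma$, non-adaptive RLDCs satisfy
\begin{equation}\label{eq:old}
n=\Omega\Bigg(\bigg(\frac{k}{\log^2|\Sigma|\cdot\log^2k}\bigg)^{1+1/\lceil q/\sigma\rceil}\Bigg).
\end{equation}
They later treated adaptive two-sided decoders \cite{GGS26}, obtaining the exponent $1+\frac1{(2+\eps)q}$ for binary codes with $\sigma=2/3$. These results leave the actual value of the exponent open.

\subsection{Main results}

Throughout, $q\ge2$ and $\delta,\sigma\in(0,1)$ are constants, and asymptotic notation hides factors that depend only on them. For an integer $r\ge1$ and $\tau\in(0,1)$, let
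\[
\Lambda(r,\tau)=\max\left\{\left\lfloor\frac{v(r-1)+1}{u}\right\rfloor\;:\;u,v\text{ positive integers},\ \frac uv>\tau\right\}.
\]
We have $\Lambda(r,\tau)\ge r$ and $\Lambda(1,\tau)=1$. For $r\ge2$, the value is either $\lceil (r-1)/\tau\rceil$ or one less. Define
\begin{equation}\label{eq:t}
t=\Lambda(q-1,\sigma)\ \text{ for RLDCs},\qquad t=\Lambda(q,2-1/\sigma)-1\ \text{ for two-sided RLDCs}.
\end{equation}
Our first two theorems hold in both models, each with its own value of $t$.

\begin{thm}[Lower bound]\label{thm:lower}
Let $C\colon\{0,1\}^k\to\Sigma^n$ be a $(q,\delta,\sigma)$-RLDC, possibly adaptive, and let $b=\log|\Sigma|$. Then
\[
n=\Omega\left(\frac{k^{1+1/t}}{b^{2+1/t}}\right).
\]
\end{thm}

Together with the trivial bound $n\ge k/b$, this is tight up to a factor $k^\eps$ for all symbol sizes from polylogarithmic upward.

\begin{thm}[Matching construction]\label{thm:upper}
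For all $q$ and $\sigma$ there is $\delta>0$ such that the following holds. For every $\eps\in(0,1)$, all large $k$, and every integer $b$ with $(\log k)^{37/\eps}\le b\le k$, there is an $\FF_2$-linear non-adaptive $(q,\delta,\sigma)$-RLDC over $\Sigma=\{0,1\}^b$ with message length $k$ and
\[
n\le k^{\eps}\cdot\max\left\{\frac kb,\ \frac{k^{1+1/t}}{b^{2+1/t}}\right\}.
\]
\end{thm}

In particular, neither adaptivity nor non-linearity changes the exponent over large alphabets. With perfect completeness we have $t\le\lceil q/\sigma\rceil-2$, so Theorem~\ref{thm:lower} improves the exponent in \eqref{eq:old} for every $q$ and $\sigma$. For $\sigma=2/3$, the values in \eqref{eq:t} are $\max\{q-1,\lceil 3q/2\rceil-4\}$ and $\max\{1,2q-4\}$, respectively.

\paragraph{Binary codes.}
By Theorem~\ref{thm:upper}, any larger exponent must rely on the alphabet being small. For bits, we double the part of the exponent in \eqref{eq:old} that exceeds~$1$.

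\begin{thm}[Binary lower bound]\label{thm:binary}
Let $C\colon\{0,1\}^k\to\{0,1\}^n$ be a non-adaptive $(q,\delta,\sigma)$-RLDC, and let $L=\lfloor\frac{q-1}{2\sigma}\rfloor+1$. Then $k=O(n^{1-1/L}\log n)$. In particular, for $q\ge3$,
\[
n=\Omega\left(\Big(\frac k{\log k}\Big)^{1+1/\lfloor (q-1)/(2\sigma)\rfloor}\right).
\]
\end{thm}

By Goldberg's reduction \cite{Goldberg24}, the same holds for adaptive linear RLDCs with $q+1$ in place of $q$. For $\sigma>1-1/q$ we have $L=\lceil q/2\rceil$, which gives the Kerenidis--de Wolf bound \cite{KW04} for non-relaxed locally decodable codes (LDCs). For even $q$, no larger exponent is known even for LDCs.

The following table lists the exponents of $k$ for $\sigma=2/3$ and perfect completeness.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|ccccccc}
$q$ & 3&4&5&6&7&8&large\\\hline
\cite{GGS25} & 6/5&7/6&9/8&10/9&12/11&13/12&$\approx1+\frac2{3q}$\\
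Theorem~\ref{thm:lower} (all alphabets) & 3/2&4/3&5/4&6/5&8/7&9/8&$\approx1+\frac2{3q}$\\
Theorem~\ref{thm:binary} (binary) & 2&3/2&4/3&4/3&5/4&6/5&$\approx1+\frac4{3q}$
\end{tabular}
\end{center}

\subsection{Path inspections}

The function $\Lambda$ solves a covering problem that underlies both Theorem~\ref{thm:lower} and Theorem~\ref{thm:upper}.

\begin{definition}[Inspection]
An \emph{$r$-inspection} of the path $1,2,\dots,N$ is a random set $Q\subseteq[N]$ of at most $r$ vertices. It \emph{covers} the edge $\{j,j+1\}$ when both endpoints lie in $Q$.
\end{definition}

\begin{lemma}[The Inspection Lemma]\label{lem:path}
Let $r\ge1$ and $\tau\in(0,1)$.
\begin{enumerate}
\item[(a)] If $N=\Lambda(r,\tau)$, some $r$-inspection contains each vertex, and covers each edge, with probability greater than $\tau$.
\item[(b)] If $N>\Lambda(r,\tau)$, no $r$-inspection covers each edge with probability at least $\tau$ and the last edge with probability greater than $\tau$.
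\end{enumerate}
\end{lemma}

We turn inspections into decoders, and we extract an inspection from the decoder of any short code.

\subsection{Related work}

\paragraph{Constructions.}
Checking a chain of consistency conditions goes back to BGHSV. Our codes are closest to those based on tensor products \cite{GRR20} and on random walks in Reed--Muller codes \cite{CGS22,AS21}. As in low-degree testing, we store the restriction of a polynomial to a subspace in a single symbol. Over a constant alphabet, Gur, Minzer, Weissenberg, and Zheng \cite{GMWZ25} achieve length $\widetilde O(k^2)$ with three queries.

\paragraph{Lower bounds.}
Gur and Lachish \cite{GL21} introduced the method of sampling the codeword and guessing the heavily queried coordinates. It was developed in \cite{DGL23,Goldreich23,GGS25,GGS26}. We take two tools from this line. Our backlogs extend the token-shifting argument of \cite{GGS25}, and we use the capped Horvitz--Thompson estimator of \cite{GGS26}. A ranked form of spreadness was also used by Carenini for property testers, as discussed in \cite{GGS26}.

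For $q=2$ and $\sigma>1/2$, Theorem~\ref{thm:binary} recovers the non-adaptive case of the exponential bound in \cite{BBC23}. For general $q$, the reductions of \cite{GKMM25,CLM26} transfer LDC bounds, including the improvements for odd $q$ \cite{AGKM23,JM25,BHKL25}, to RLDCs whose soundness error is exponentially small in $q$.

\paragraph{Other tools.}
Section~\ref{sec:binary} builds on the idea of Kerenidis and de Wolf \cite{KW04} that one quantum query can replace two classical ones. Our way of halving sets and discarding collisions parallels the Kikuchi matrix method \cite{AGKM23}. Our conditioning argument is a variant of correlation rounding \cite{Mon08,RT12}.

Caracci, D\"urr, and Verschae \cite{CDV24} solve a search game on a path that is closely related to Lemma~\ref{lem:path}, with the same case split on a greatest common divisor and the same use of blocks. Our counting argument views an inspection as a bin packing with fragmentation \cite{MR01}.

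\subsection{Open problem}

We do not determine the exponent for binary codes. A constant factor in the coefficient of $1/q$ still separates Theorem~\ref{thm:binary} from the known constructions, and its proof uses both non-adaptivity and perfect completeness. Our results also concern only constant $q$, $\delta$, and $\sigma$. What is the optimal exponent over a fixed alphabet?

\section{Proof overview}

\subsection{From inspections to codes}

The code of Theorem~\ref{thm:upper} consists of $t+1$ tables. A random walk selects one entry in each. The first entry contains $x_i$. The last entry is almost uniformly distributed, so it is probably uncorrupted. Consecutive entries can be compared, and a wrong entry rarely agrees with a correct successor. Thus a wrong value of $x_i$ almost always creates an inconsistent edge on a path with $t+1$ vertices. The decoder uses an inspection to look for it.

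\subsection{From codes to inspections}

The proof of Theorem~\ref{thm:lower} finds this structure in an arbitrary decoder.
\begin{itemize}
\item \textbf{Step 1: Finding the path.} We sort the coordinates into $N=t+2$ buckets, from the most frequently queried to the least. Sweeping from the last bucket to the first, we serve the queries at a rate of one per bucket and carry the rest as a backlog. The buckets at which a query is served form a $q$-inspection $Q$.
\item \textbf{Step 2: Finding two similar codewords.} If the code is too short, two codewords $y,y'$ with different $i$-th message bits agree on a typical random sample. The sample predicts the decoder's behavior on queries that leave no backlog.
\item \textbf{Step 3: Cutting at an edge.} Consider the word equal to $y'$ on the first $j$ buckets and to $y$ on the rest. We show that the decoder is fooled if $j+1\notin Q$, and also if $j\notin Q$. Soundness therefore forces $Q$ to cover every edge often, contradicting Lemma~\ref{lem:path}.
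\end{itemize}

\subsection{Binary codes}

With quantum samples, the backlog can be served at a rate of two queries per bucket. This alone gains nothing against a decoder that puts one query in each bucket. However, a backlog of one is a single bit, and a single bit exposes a cut with probability at most about $1/2$. So the decoder needs $2\sigma$ queries per bucket on average.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:comb} contains the combinatorial lemmas. Sections~\ref{sec:lower}, \ref{sec:upper}, and \ref{sec:binary} prove Theorems~\ref{thm:lower}, \ref{thm:upper}, and \ref{thm:binary}. These three sections are independent of one another.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}

Logarithms are in base two, $h_2$ is the binary entropy function, and $a^+=\max\{a,0\}$. A set $W\sim\Bin([n],p)$ contains each element independently with probability $p$. We write $y_S$ for the restriction of a word $y$ to $S$. For binary $y$, let $\chi_I(y)=(-1)^{\sum_{v\in I}y_v}$. Distances between distributions are in total variation.

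\subsection{Concentration and information inequalities}

\begin{lemma}[McDiarmid and Reed \cite{MR06}]\label{lem:MR}
Let $a\ge1$. Let $g$ be a non-negative function on subsets of $[n]$ such that, for all $W$ and $v$,
\[
0\le g(W)-g(W\setminus\{v\})\le1,\qquad\sum_{v\in[n]}\big(g(W)-g(W\setminus\{v\})\big)\le a\,g(W).
\]
Then for $W\sim\Bin([n],p)$ and $s>0$, we have $\Pr[|g(W)-\E g|\ge s]\le2\exp\big(-\frac{s^2}{2a(\E g+s)}\big)$.
\end{lemma}

\begin{lemma}[Random access bound, cf.\ \cite{Nay99}]\label{lem:nayak}
Let a uniform $X\in\{0,1\}^k$ be encoded in a quantum register whose average state has von Neumann entropy at most $s$. There is $i\in[k]$ such that the outcome $O$ of any measurement of the register satisfies $I(X_i;O)\le s/k$.
\end{lemma}

Indeed, writing $\mathsf R$ for the register, independence of the bits gives $\sum_iI(X_i;\mathsf R)\le I(X;\mathsf R)\le s$, and measuring cannot increase mutual information.

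\subsection{Decoders and runs}

Completeness makes $C$ injective in both models, so $k\le nb$. For a fixed index $i$, the decoder is a distribution $\mu$ over decision trees of depth at most $q$. We may assume that no root-to-leaf path repeats a query.

A \emph{run} $\omega$ is a tree together with one of its leaves. It has a query set $S_\omega$, answers to these queries, and an output. Its \emph{weight} $\mu(\omega)$ is the probability of its tree. A run is \emph{consistent} with a word $w$ if its answers agree with $w$. The runs consistent with $w$ have total weight $1$. The \emph{load} $\lambda_w(v)$ is the probability that the decoder queries $v$ on input $w$. Thus $\sum_v\lambda_w(v)\le q$.

\section{Inspections and backlogs}\label{sec:comb}

\subsection{The inspection lemma}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
Both parts are immediate for $r=1$, so let $r\ge2$.

\paragraph{Part (a).}
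Choose $u,v$ with $u/v>\tau$ and $uN\le v(r-1)+1$. Consider the $v$ windows $\{a(r-1)+1,\dots,a(r-1)+r\}$ for $0\le a<v$. Every two consecutive integers in $[uN]$ lie in a common window. Let $Q$ be a uniformly random window, reduced modulo $N$. Each edge of the path has $u$ lifts to $[uN]$. Since $r\le N$, no window contains two of them. So each edge, and hence each vertex, lies in $Q$ with probability at least $u/v$.

\paragraph{Part (b).}
The assumption $N>\Lambda(r,\tau)$ gives $N>r$, and it says that
\begin{equation}\label{eq:farey}
uN\le v(r-1)+1\quad\Longrightarrow\quad u/v\le\tau.
\end{equation}
Suppose that an inspection as in (b) exists, and let $g=\gcd(r-1,N)$.

First assume $g>1$. Cut the path into blocks of $g$ vertices. There are $N(1-1/g)$ edges inside blocks, and the last edge is one of them. A set of $r$ vertices meets at least $(r-1)/g+1$ blocks, so it covers at most $(r-1)(1-1/g)$ such edges. Smaller sets cover no more. Taking expectations gives $\tau N<r-1$. This contradicts \eqref{eq:farey} for $(u,v)=(r-1,N)$.

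Now assume $g=1$. There are positive integers with $uN=v(r-1)+1$, so \eqref{eq:farey} gives
\begin{equation}\label{eq:bezout}
\tau>(r-1)/N.
\end{equation}
Choose an inspection that maximizes the least covering probability of an edge and, subject to this, the covering probability of the last edge. These are linear programs with rational data. So we may take $Q$ uniform on a list of $V$ sets that covers each edge at least $U$ times, where one of the following holds:
\begin{itemize}
\item $U/V>\tau$; or
\item $U/V=\tau$, and the last edge is covered more than $U$ times.
\end{itemize}
Assign each edge to exactly $U$ of the sets covering it. The edges assigned to one set form vertex-disjoint maximal subpaths, which we call \emph{pieces}. At each inner vertex of the path, as many pieces end as begin. Hence the pieces can be joined into $U$ copies of the whole path.

Form a bipartite multigraph on the copies and the sets, in which each piece links its copy to its set. A connected component with $u$ copies and $v$ sets has $v\ge1$ and contains $e\ge u+v-1$ pieces. These pieces have $u(N-1)+e$ vertices in total, so
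\begin{equation}\label{eq:count}
u(N-1)+(u+v-1)\le vr,\qquad\text{that is,}\qquad uN\le v(r-1)+1.
\end{equation}
By \eqref{eq:farey}, every component has $u/v\le\tau$. So the second case holds, and every component has $u/v=\tau$. Some set covers the last edge without being assigned it, so its vertex $N$ lies in none of its pieces. For the component of this set, \eqref{eq:count} is strict. This gives $\tau\le(r-1)/N$, contradicting \eqref{eq:bezout}.
\end{proof}

\subsection{Backlogs}

Fix sets $\emptyset=K_0\subseteq K_1\subseteq\dots\subseteq K_N=[n]$, with \emph{buckets} $B_j=K_j\setminus K_{j-1}$, and fix a \emph{speed} $s\in\{1,2\}$.

\begin{definition}
Let $j\in[N]$. A set $P$ is \emph{$j$-sparse} if $|P\cap K_{j+r}|\le sr$ for all $0\le r\le N-j$. The \emph{backlog} of a set $S$ at $j$ is
\[
d_j(S)=\max_{0\le r\le N-j}\big(|S\cap(K_{j+r}\setminus K_{j-1})|-sr\big).
\]
\end{definition}

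Subsets of $j$-sparse sets are $j$-sparse. Also $d_j(S)\ge0$, with equality exactly when $S\setminus K_{j-1}$ is $j$-sparse.

\begin{lemma}\label{lem:backlog}
Put $d_{N+1}=0$.
\begin{enumerate}
\item[(a)] $d_j(S)=|S\cap B_j|+(d_{j+1}(S)-s)^+$, and $\sum_{j=1}^N\min\{d_j(S),s\}\le|S|$.
\item[(b)] List a $j$-sparse set $P$ as $v_1,v_2,\dots$ in order of buckets. For $a\le|P|$, the index $\ell=j+\lceil a/s\rceil-1$ satisfies $\ell<N$ and $v_a\notin K_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The recursion follows by separating $r=0$ from $r\ge1$. It gives
\[
\min\{d_j,s\}=|S\cap B_j|+(d_{j+1}-s)^+-(d_j-s)^+,
\]
and summing over $j$ proves (a). For (b), the bound $a\le|P|\le s(N-j)$ gives $\ell<N$. Moreover, $|P\cap K_\ell|\le s(\lceil a/s\rceil-1)<a$.
\end{proof}

\section{RLDC lower bounds over arbitrary alphabets}\label{sec:lower}

\subsection{The capped estimator}

Fix an index $i$ and numbers $p,\eps\in(0,1)$. A \emph{test} consists of a kernel $K\subseteq[n]$, a scale $m>0$, and a set $\F$ of runs whose answers on $K$ all agree with one assignment to $K$. The \emph{petal} of a run is $P_\omega=S_\omega\setminus K$. Let $\F[y]$ be the set of runs in $\F$ whose answers on the petal agree with the word $y$. These runs are consistent with a single word, so $\mu(\F[y])\le1$.

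Following \cite{GGS26}, let $Z(y,W)$ be the maximum of $\sum_{\omega\in\F[y]}f(\omega)$ subject to
\[
0\le f(\omega)\le g_W(\omega):=\mu(\omega)\,p^{-|P_\omega|}\,\mathbb I[P_\omega\subseteq W],
\qquad
\sum_{\omega:\,v\in P_\omega}f(\omega)\le\Gamma:=\frac2{\eps pm}\ \text{ for all }v.
\]
This number depends on $y$ only through $y_W$. Let $\bar Z(y)$ be its mean over $W\sim\Bin([n],p)$. Parts (b) and (c) below adapt the analysis in \cite{GGS26}. Part (a) will let us keep runs away from a prescribed set.

\begin{lemma}\label{lem:cap}
The following hold for every test and every word $y$.
\begin{enumerate}
\item[(a)] For every $B\subseteq[n]\setminus K$, the runs in $\F[y]$ that make no query in $B$ have weight at least $\bar Z(y)-2|B|/(\eps m)$.
\item[(b)] $\Pr[|Z(y,W)-\bar Z(y)|\ge\eps]\le2\exp(-\eps^3pm/(8q))$.
\item[(c)] Let $\G\subseteq\F[y]$. Suppose that each petal of $\G$ can be listed as $v_1,v_2,\dots$ so that the runs of $\G$ querying $v_a$ have weight at most $(p/2)^{a-1}/m$. Then $\bar Z(y)\ge\mu(\G)-\eps$.
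\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_W$ be an optimal solution for $W$.

(a) The function $\bar f=\E f_W$ is at most $\mu$ and has total $\bar Z(y)$. The $f_W$-weight of the petals containing $v$ is at most $\Gamma$, and it is zero unless $v\in W$. So their $\bar f$-weight is at most $p\Gamma=2/(\eps m)$. Now discard the runs that meet $B$.

(b) Setting $f_W$ to zero on the petals containing $v$ gives a feasible solution for $W\setminus\{v\}$. Hence $Z(y,W)-Z(y,W\setminus\{v\})$ lies between $0$ and the $f_W$-weight of those petals. These weights are at most $\Gamma$ each, and their sum over $v$ is at most $qZ(y,W)$. Apply Lemma~\ref{lem:MR} to $Z/\Gamma$ with $a=q$ and $s=\eps/\Gamma$. Since $\bar Z(y)\le1$ by (a), the resulting bound is at most $2\exp(-\eps^2/(4q\Gamma))$.

(c) For $\omega\in\G$, let $J_W(\omega)$ be the sum of $g_W(\omega')$ over all $\omega'\in\G$ with $P_{\omega'}\cap P_\omega\ne\emptyset$. Put $f(\omega)=g_W(\omega)$ if $\omega\in\G$ and $J_W(\omega)\le\Gamma$, and put $f(\omega)=0$ otherwise. This $f$ is feasible, and $f\ge g_W-g_WJ_W/\Gamma$ on $\G$.

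We have $\E[g_W(\omega)g_W(\omega')]=\mu(\omega)\mu(\omega')p^{-|P_\omega\cap P_{\omega'}|}$. If $v_a$ is the last element of $P_\omega$ that lies in $P_{\omega'}$, the intersection has size at most $a$. Grouping the runs $\omega'$ by $a$ gives
\[
\E[g_W(\omega)J_W(\omega)]\le\mu(\omega)\sum_{a\ge1}\frac{(p/2)^{a-1}}{m}\,p^{-a}=\frac{2\mu(\omega)}{pm}=\eps\Gamma\mu(\omega).
\]
Thus $\E f(\omega)\ge(1-\eps)\mu(\omega)$ for each $\omega\in\G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Let $c$ be the completeness parameter, so $c=1$, or $c=\sigma$ in the two-sided model. Put
\[
\tau=1-\frac{1-\sigma}{c},\qquad N=t+2,\qquad\zeta=(\delta/4)^q.
\]

\begin{claim}\label{clm:eps}
There is $\eps\in(0,1)$, depending only on $q,\delta,\sigma$ and the model, such that no $q$-inspection $Q$ of $[N]$ has all of the following properties.
\begin{enumerate}
\item[(I1)] Each edge is covered with probability at least $\tau-8\eps/c$.
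\item[(I2)] The last edge is covered with probability at least $(\tau-5\eps/c)/(1-\zeta)$.
\item[(I3)] If $c=1$, then $\Pr[1\notin Q]\le3\eps$.
\end{enumerate}
\end{claim}

\begin{proof}
Otherwise compactness gives such a $Q$ for $\eps=0$. In the two-sided model $N=\Lambda(q,\tau)+1$, so $Q$ contradicts Lemma~\ref{lem:path}(b). If $c=1$, then $Q\setminus\{1\}$ is a $(q-1)$-inspection of the path $2,\dots,N$. This path has $\Lambda(q-1,\tau)+1$ vertices, and the same lemma applies.
\end{proof}

Fix this $\eps$, and set
\[
p=\frac{k}{3nb}\le\frac13,\qquad A=\frac{64q^2}{\eps^3},\qquad\rho=\frac{Ab}{p}.
\]
We derive a contradiction from the assumption
\begin{equation}\label{eq:assume}
2^{2q/\eps^2}\cdot\frac Ap\cdot(2\rho)^t\le\frac{\delta n}2.
\end{equation}
This suffices: the failure of \eqref{eq:assume} gives $n=O(b^t(nb/k)^{t+1})$, that is, $n^t=\Omega(k^{t+1}/b^{2t+1})$.

\paragraph{The buckets.}
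Fix an index $i$ and a message $x'$, and let $y'=C(x')$. We use the scales $m=2^uA/p$ for integers $u\ge0$. Let $K(m)=\{v:\lambda_{y'}(v)>1/m\}$. Summing a geometric series for each $v$ gives
\[
\sum_m\frac{|K(m)|}{m}\le2\sum_v\lambda_{y'}(v)\le2q.
\]
Call $m$ \emph{thin} if $|K(m)|\le\eps^2m$. At most $2q/\eps^2$ scales are not thin. Let $m_1$ be the least thin scale, and let $m_{j+1}$ be the least thin scale that is at least $\rho m_j$. Set $K_j=K(m_j)$ for $1\le j<N$, with $K_0=\emptyset$ and $K_N=[n]$.

Each scale that is not thin is skipped at most once, so $m_{N-1}$ is at most the left side of \eqref{eq:assume}. Hence $|K_{N-1}|\le\delta n/2$. Assumption \eqref{eq:assume} also gives $\delta n\ge4q$.

\paragraph{The tests.}
For each $j\in[N]$, we define three tests with kernel $K_{j-1}$ and scale $m_j$. Their sets of runs are:
\begin{itemize}
\item $\F_j$, the runs that output $x'_i$ and whose answers on $K_{j-1}$ agree with $y'$;
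\item $\F_j^+$, the runs in $\F_j$ with a query in $B_{j-1}$, where $B_0=\emptyset$;
\item $\F_j^1$, the runs in $\F_j$ with exactly one query outside $K_{j-1}$.
\end{itemize}
An \emph{$i$-test} is a test that arises in this way from the index $i$ and some message.

\begin{claim}\label{clm:pair}
There are an index $i$ and messages $x,x'$ with $x_i\ne x'_i$ such that $|\bar Z(C(x))-\bar Z(C(x'))|\le2\eps$ for every $i$-test.
\end{claim}

\begin{proof}
We first count the $i$-tests of scale $m=2^uA/p$. Let $m'=m/\rho=2^u/b$. Let $U$ be the set of coordinates that label a node of a random tree with probability greater than $1/m'$. This set does not depend on the message. A tree has fewer than $|\Sigma|^q$ query nodes, so $|U|\le|\Sigma|^qm'$.

A non-empty kernel of a test of scale $m$ has the form $K(m_{j-1})$ for a thin scale $m_{j-1}\le m'$. So every kernel is a subset of $U$ of size at most $m'$. The number of such subsets is at most
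\[
|\Sigma|^{qm'}(1+|\Sigma|^{-q})^{|U|}\le(e|\Sigma|^q)^{m'}.
\]
A test is determined by its kernel, the assignment to the kernel, the subset $B_{j-1}$, the output bit, and its kind. The number of tests is therefore at most $6(2e|\Sigma|^{q+1})^{m'}\le6\cdot2^{3q2^u}$.

Call $W$ \emph{accurate} for $(i,x)$ if $|Z(C(x),W)-\bar Z(C(x))|<\eps$ for all $i$-tests. By Lemma~\ref{lem:cap}(b), this fails with probability at most
\[
\sum_{u\ge0}12\cdot2^{3q2^u}e^{-8q2^u}<0.01.
\]
Suppose the claim is false. Then any two messages for which $W$ is accurate, and whose codewords agree on $W$, have the same $i$-th bit. So for uniform $X$, each $X_i$ can be predicted from $(W,C(X)_W)$ with error at most $0.01$. By Fano's inequality,
\[
k(1-h_2(0.01))\le I(X;W,C(X)_W)\le pnb=k/3,
\]
which is false.
\end{proof}

\paragraph{The inspection.}
Fix $i,x,x'$ as in the claim. Let $y=C(x)$ and $y'=C(x')$, and use the buckets and tests of $x'$. Call a run \emph{honest} if it is consistent with $y'$ and outputs $x'_i$. The honest runs have total weight $c'\ge c$. Draw an honest run $\omega$ with probability $\mu(\omega)/c'$, and let
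\[
Q=\{j\in[N]:d_j(S_\omega)\ge1\},
\]
where backlogs have speed $1$. By Lemma~\ref{lem:backlog}(a), $Q$ is a $q$-inspection.

\begin{claim}\label{clm:transfer}
Let $\F\in\{\F_j,\F_j^+,\F_j^1\}$, and let $\G\subseteq\F$ be a set of honest runs with $j\notin Q$. Then $\mu(\F[y])\ge\mu(\G)-3\eps$. If $j<N$, the runs in $\F[y]$ that avoid $B_j$ have weight at least $\mu(\G)-5\eps$.
\end{claim}

\begin{proof}
The petals of $\G$ are $j$-sparse. By Lemma~\ref{lem:backlog}(b), each can be listed so that
\[
\lambda_{y'}(v_a)\le1/m_{j+a-1}\le(p/2)^{a-1}/m_j.
\]
Lemma~\ref{lem:cap}(c) gives $\bar Z(y')\ge\mu(\G)-\eps$, so $\bar Z(y)\ge\mu(\G)-3\eps$. Now apply Lemma~\ref{lem:cap}(a) with $B=\emptyset$ and with $B=B_j$, using $|B_j|\le\eps^2m_j$ for $j<N$.
\end{proof}

It remains to show that $Q$ has the three properties in Claim~\ref{clm:eps}.

\paragraph{Property (I1).}
Let $1\le j<N$, and let $w$ equal $y'$ on $K_j$ and $y$ elsewhere. This word is $\delta$-close to $y$. So the runs consistent with $w$ that output $x'_i$ have weight at most $1-\sigma$.

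These runs include two disjoint families: the runs in $\F_j[y]$ that avoid $B_j$, and the runs in $\F_{j+1}^+[y]$, which all meet $B_j$. By Lemma~\ref{lem:backlog}(a), an honest run with $j\in Q$ and $j+1\notin Q$ meets $B_j$, so it lies in $\F_{j+1}^+$. Two applications of Claim~\ref{clm:transfer} give
\[
1-\sigma\ge c'\Pr[j\notin Q]+c'\Pr[j\in Q,\ j+1\notin Q]-8\eps.
\]
Hence the edge $\{j,j+1\}$ is uncovered with probability at most $1-\tau+8\eps/c$.

\paragraph{Property (I2).}
Let $R\subseteq[n]$ be a uniformly random set of size $\lfloor\delta n/2\rfloor$, and let $\beta=|R|/n$. Since $\delta n\ge4q$, any fixed set of at most $q$ coordinates lies in $R$ with probability at least $\zeta$. Let $w$ equal $y'$ on $K_{N-1}\cup R$ and $y$ elsewhere. Again $w$ is $\delta$-close to $y$. Write
\[
\pi_0=\Pr[N\notin Q],\qquad\pi_1=\Pr[N\in Q,\ N-1\notin Q],\qquad\pi_2=\Pr[N-1,N\in Q].
\]
Honest runs of the first kind avoid $B_N$. Those of the second kind have one query in $B_N$ and none in $B_{N-1}$, so they lie in $\F^1_{N-1}$.

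The following two disjoint families of runs are consistent with $w$ and output $x'_i$.
\begin{itemize}
\item Honest runs with all queries in $K_{N-1}\cup R$. Their expected weight is at least $c'(\pi_0+\beta\pi_1+\zeta\pi_2)$.
\item Runs in $\F^1_{N-1}[y]$ whose single petal element lies outside $K_{N-1}\cup R$. By Claim~\ref{clm:transfer}, their expected weight is at least $(1-\beta)c'\pi_1-5\eps$.
\end{itemize}
Soundness gives $1-\sigma\ge c'(1-(1-\zeta)\pi_2)-5\eps$, which implies (I2).

\paragraph{Property (I3).}
The runs in $\F_1[y]$ are consistent with the codeword $y$ and output the wrong bit. If $c=1$ they have weight $0$, so Claim~\ref{clm:transfer} gives $\Pr[1\notin Q]\le3\eps$.

\medskip
This contradicts Claim~\ref{clm:eps} and proves Theorem~\ref{thm:lower}.\qed

\section{A matching construction}\label{sec:upper}

In this section we prove Theorem~\ref{thm:upper}.

\subsection{The code}

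Let $\FF$ be a field of characteristic two and size $F$, and let $d=\lfloor\delta F\rfloor-1$. Let $1\le e\le m$ and $\ell\ge1$ be integers, and put $D=tm+e$. Split the $D$ variables into $t$ blocks of size $m$ and a last block of size $e$.

For $\alpha\in\FF^{m-e}$ and $j\le t$, let $V_{j,\alpha}\subseteq\FF^D$ consist of the vectors that equal $(u,u_1\alpha)$ on block $j$, for some $u\in\FF^e$, and vanish elsewhere. For every $\alpha$, let $V_{t+1,\alpha}$ consist of the vectors supported on the last block. All of these are subspaces of dimension $e$.

Fix an interpolating set of $\binom{D+d}{D}$ points for the polynomials of total degree at most $d$ on $\FF^D$. The message bits, padded with zeros, are the values of $\ell$ such polynomials on this set. The codeword has one coordinate for each triple $(j,\alpha,\Phi)$, where $\Phi$ is a coset of $V_{j,\alpha}$. The symbol there lists the coefficients of the restrictions of the $\ell$ polynomials to $\Phi$, in a fixed affine parametrization. The code is $\FF_2$-linear, a symbol needs at most $\ell F^e\log F$ bits, and
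\[
n=(t+1)F^{tm+m-e}.
\]
Every received symbol is also read as a list of polynomials of degree at most $d$.

\subsection{The decoder}

Let $x_i=f(z_0)$, where $f$ is one of the $\ell$ polynomials. For $j=1,\dots,t+1$, choose $\alpha_j$ uniformly, let $\Phi_j=z_{j-1}+V_{j,\alpha_j}$, and choose $z_j\in\Phi_j$ uniformly. Sampling this walk requires no queries. Let $g_j$ be the polynomial that the received word lists for $f$ at $(j,\alpha_j,\Phi_j)$. Say that the edge $\{j,j+1\}$ is \emph{violated} if $g_j(z_j)\ne g_{j+1}(z_j)$.

\begin{lemma}\label{lem:walk}
If the received word is $\delta$-close to $C(x)$, then the probability that $g_1(z_0)\ne x_i$ and no edge is violated is at most $(2t+1)\delta$.
\end{lemma}

\begin{proof}
On this event, let $j$ be the largest index with $g_j\ne f|_{\Phi_j}$. If $j\le t$, then $g_j(z_j)=f(z_j)$. Given $\alpha_j$ and $\Phi_j$, the point $z_j$ is uniform in $\Phi_j$. By the Schwartz--Zippel lemma, these cases have total probability at most $td/F$.

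If $j=t+1$, the last coordinate of the walk is corrupted. Each of the first $t$ steps moves by a vector $(u,u_1\alpha)$ in its own block. Every value of this vector with $u_1\ne0$ has probability exactly $F^{-m}$. So, outside an event of probability at most $t/F$, each triple $(t+1,\alpha,\Phi)$ is reached with probability at most $F^{-tm-(m-e)}=(t+1)/n$. This case therefore has probability at most $t/F+(t+1)\delta$. Finally, $(d+1)/F\le\delta$.
\end{proof}

The decoder picks $Q\subseteq[t+1]$ independently of the walk and reads $g_j$ for $j\in Q$. It outputs $\bot$ if $Q$ covers a violated edge. Otherwise, if $1\in Q$, it outputs $g_1(z_0)$, or $\bot$ if this value is not a bit. If $1\notin Q$, it outputs a uniformly random bit.

\paragraph{Perfect completeness.}
Here $t=\Lambda(q-1,\sigma)$. Apply Lemma~\ref{lem:path}(a) to the path $2,\dots,t+1$, and add the vertex $1$. The resulting set $Q$ has at most $q$ elements and covers each edge of $[t+1]$ with probability at least some $\theta>\sigma$. The decoder never errs on codewords. By Lemma~\ref{lem:walk}, its soundness error is at most $1-\theta+(2t+1)\delta$. This is less than $1-\sigma$ for small $\delta$.

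\paragraph{Two-sided error.}
Here $t+1=\Lambda(q,\tau)$ with $\tau=2-1/\sigma$. Let $\pi$ be the law of a $q$-inspection of $[t+1]$ that covers each edge with probability at least $\theta>\tau$. In particular, $\pi(1\notin Q)\le1-\theta$. Choose each set $Q$ with probability $\sigma\pi(Q)$ if $1\in Q$, and with probability $2\sigma\pi(Q)$ otherwise. These probabilities sum to at most $\sigma(2-\theta)<1$. With the remaining probability, output $\bot$.

Each $Q$ contributes at most $\sigma\pi(Q)$ to the probability of a given output bit. On a codeword, it contributes exactly this much to the correct bit. So the completeness is $\sigma$.

For soundness, fix the walk. If $g_1(z_0)=x_i$, only the sets with $1\notin Q$ can produce the wrong bit. If some edge is violated, only the sets that do not cover it can do so. Hence the soundness error is at most $\sigma(1-\theta)+(2t+1)\delta$. For small $\delta$, this is less than $\sigma(1-\tau)=1-\sigma$.

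\subsection{Parameters}

Let $\gamma=\eps/9$, and let $F$ be the least power of two with $F\ge(\log k)^{2/\gamma}$. For large $k$ we have $b\ge F^2$. Let $m$ be the least positive integer with $F^{(1-2\gamma)tm}\ge Fk/b$, and set
\[
e=\min\{m,\lfloor\log_Fb\rfloor-1\},\qquad\ell=\lceil b/F^{e+1}\rceil.
\]
A symbol needs at most $2b(\log F)/F\le b$ bits. For large $k$ we have $D\le2tm\le\log k$, and so $d/D\ge F^{1-\gamma}$. The number of message bits that fit is therefore
\[
\ell\binom{D+d}{D}\ge bF^{-e-1}F^{(1-\gamma)D}\ge bF^{(1-2\gamma)tm-1}\ge k.
\]
By the minimality of $m$, we have $F^m\le F^3(k/b)^{1/t}k^{4\gamma/t}$. Also $F^{m-e}\le\max\{1,F^{m+2}/b\}$. Thus
\[
n\le(t+1)F^{3t+5}k^{8\gamma}\cdot\frac kb\cdot\max\left\{1,\frac{(k/b)^{1/t}}{b}\right\}.
\]
Since $(t+1)F^{3t+5}\le k^\gamma$ for large $k$, Theorem~\ref{thm:upper} follows.\qed

\section{Binary RLDC lower bounds}\label{sec:binary}

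For $0<p\le1/2$ and $y\in\{0,1\}^n$, define the state
\[
|\psi_y\rangle=\bigotimes_{v\in[n]}\big(\sqrt{1-p}\,|0\rangle+(-1)^{y_v}\sqrt p\,|1\rangle\big)=\sum_{z\subseteq[n]}\sqrt{\pi(z)}\,\chi_z(y)\,|z\rangle,
\]
where $\pi$ is the law of $\Bin([n],p)$. The density matrix of each qubit has diagonal $(1-p,p)$. So for a random $y$, the average state of $r$ copies has entropy at most $rn\,h_2(p)$.

\subsection{Measuring parities}

A classical sample contains $a$ given coordinates with probability $p^a$. In the next lemma, $p^{\lceil a/2\rceil}$ takes the place of this quantity.

\begin{lemma}\label{lem:measure}
Let $0<\xi\le1/2$ and $M>0$. Let $\nu$ be a measure of total mass at most $1$ on non-empty subsets of $[n]$ of size at most $q$. Suppose that each $I\in\supp(\nu)$ can be listed as $v_1,v_2,\dots$ so that
\[
\nu(\{I':v_a\in I'\})\le p^{\lceil a/2\rceil}/M\quad\text{for all }a.
\]
Then there is a measurement of $|\psi_y\rangle$, independent of $y$, whose outcome is a function $\hat g\colon\supp(\nu)\to\mathbb R$ with the following property. For every $y$, and every family $\HH$ of functions $h\colon\supp(\nu)\to[-1,1]$ with $\ln(2|\HH|)\le\xi^3M/(q2^q)$,
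\[
\E\max_{h\in\HH}\Big|\sum_Ih(I)\big(\hat g(I)-\nu(I)\chi_I(y)\big)\Big|\le8\xi.
\]
\end{lemma}

\begin{proof}
Append to each set of odd size a private new coordinate on which $y$ is $0$. The measurement prepares these extra qubits itself, and the hypothesis remains true. The two \emph{halves} of $I$ are its odd-indexed and its even-indexed elements.

\paragraph{Active sets.}
Let $R=\xi M/(q2^q)$. Form a random family $\mathcal R$ by including each $I$ independently with probability
\[
\theta_I=\frac{R\nu(I)}{2(p(1-p))^{|I|/2}}.
\]
This is at most $1$, because $\nu(I)\le p^{|I|/2}/M$. For a set $z$ of coordinates, call $I$ \emph{active} if $I\in\mathcal R$ and $z\cap I$ is a half of $I$. Let $\A(z)$ be the family of active sets. Call an active set \emph{isolated} if it meets no other active set. For $z\sim\pi$, the set $I$ is active with probability $R\nu(I)$, and these events are independent for pairwise disjoint sets.

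Condition on $I$ being active with $z\cap I=H$. Let $I'\ne I$ meet $I$, and let $v_a$ be the last element of $I$ that lies in $I'$. Then $|I'\cap H|\le\lceil a/2\rceil$. So $I'$ is active with conditional probability at most
\[
2\theta_{I'}\,p^{|I'|/2-\lceil a/2\rceil}\le2^qR\,\nu(I')\,p^{-\lceil a/2\rceil}.
\]
Summing over $I'$, grouped by $a\le q$, gives
\begin{equation}\label{eq:isolated}
\Pr[I\text{ is not isolated}\mid I\text{ is active}]\le q2^qR/M=\xi.
\end{equation}

\paragraph{The measurement.}
Draw $\mathcal R$. Measure the value of $\A(z)$, using the projectors $\Pi_\A$ onto the span of $\{|z\rangle:\A(z)=\A\}$. The outcome $\A$ has the law of $\A(z)$ for $z\sim\pi$. Then measure every qubit in the Hadamard basis, and let $s_I$ be the product of the $\pm1$ outcomes on $I$. Let $\A^*$ be the family of isolated sets in $\A$. Output $\hat g(I)=s_I/R$ for $I\in\A^*$, and $\hat g(I)=0$ otherwise.

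\paragraph{Few signs are wrong.}
The sign $s_I$ is the outcome of the observable $\mathsf X_I\colon|z\rangle\mapsto|z\triangle I\rangle$. If $I$ is active for $z$, then it is active for $z\triangle I$, and $\pi(z\triangle I)=\pi(z)$. Hence, for fixed $\mathcal R$,
\[
\E\big[\mathbb I[I\in\A]\,s_I\big]=\sum_{\A\ni I}\langle\psi_y|\Pi_\A\mathsf X_I\Pi_\A|\psi_y\rangle=\chi_I(y)\Pr_{z\sim\pi}[I\in\A(z)=\A(z\triangle I)].
\]
The families $\A(z)$ and $\A(z\triangle I)$ coincide if $I$ is isolated in both. Averaging over $\mathcal R$ and using \eqref{eq:isolated} for $z$ and for $z\triangle I$, we get
\[
\Pr[I\in\A,\ s_I\ne\chi_I(y)]=\tfrac12\Pr[I\in\A(z),\ \A(z)\ne\A(z\triangle I)]\le\xi R\nu(I).
\]
So replacing every $s_I$ with $\chi_I(y)$ changes the expectation in the lemma by at most $2\xi$.

\paragraph{The isolated sets are representative.}
For a function $G$ on $\supp(\nu)$, let
\[
\mathcal D(G)=\frac1R\sum_{I\in\A^*}G(I)-\sum_I\nu(I)G(I).
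\]
Suppose that $0\le G\le2$. Expand $\prod_{I\in\A^*}\big(1+(e^{\xi G(I)}-1)\big)$. Each term corresponds to a family of pairwise disjoint active sets. As in the disjointness lemma of Erd\H os and Tetali \cite{ET90}, independence gives
\[
\E\prod_{I\in\A^*}e^{\xi G(I)}\le\exp\Big(R\sum_I\nu(I)(e^{\xi G(I)}-1)\Big).
\]
Since $e^u-1\le u+u^2$ on $[0,1]$, it follows that $\E e^{\xi R\mathcal D(G)}\le e^{4\xi^2R}$.

Apply this to the functions $G(I)=1\pm h(I)\chi_I(y)$, of which there are at most $2|\HH|\le e^{\xi^2R}$. Jensen's inequality gives $\E\max_G\mathcal D(G)\le5\xi$. By \eqref{eq:isolated}, we also have $\E\,\mathcal D(1)\ge-\xi$. Since $\mathcal D$ is linear, $\E\max_h|\mathcal D(h\chi)|\le6\xi$. Adding the error from wrong signs completes the proof.
\end{proof}

\subsection{Removing correlations}

Let $C$ and $L$ be as in Theorem~\ref{thm:binary}, and let $N=L+1$. For a small constant $\xi\le1/30$, set
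\[
A=\frac{2q^22^q}{\xi^3},\qquad p=A\Big(\frac q{\delta n}\Big)^{1/L},\qquad m_j=\Big(\frac Ap\Big)^j,\qquad J=\Big\lceil\frac N\xi\Big\rceil,\qquad\eps=\sqrt{66N2^q\xi}.
\]
We may assume that $n$ is large enough that $p\le1/2$.

For a given index $i$, let $S$ be the decoder's random query set, and let $\lambda(v)=\Pr[v\in S]$. Define $K_j=\{v:\lambda(v)>1/m_j\}$ for $0\le j\le L$, and $K_N=[n]$. Then $K_0=\emptyset$, and $|K_j|\le qm_j\le\delta n$ for $j\le L$. Sparsity and backlogs now have speed $2$. For a random message $X$, write $Y=C(X)$ and $V_j=(X_i,Y_{K_{j-1}})$.

\begin{lemma}\label{lem:decouple}
Suppose that $k\ge JNn\,h_2(p)/\xi$. Then there are an index $i$, a distribution of $X$, and numbers $\eps_j(S)\ge0$ such that:
\begin{enumerate}
\item[(a)] $X_i$ takes each value with probability at least $1/3$.
\item[(b)] For every $j\in[N]$, every query set $S$, and every $j$-sparse $P\subseteq S$, the law of $(V_j,Y_P)$ is within $\eps_j(S)$ of the product of its two marginals.
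\item[(c)] $\E_S\,\eps_j(S)\le\eps$ for every $j\in[N]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a uniform $X$, encoded in $JN$ copies of $|\psi_Y\rangle$. By Lemma~\ref{lem:nayak}, there is an index $i$ such that $I(X_i;O)\le\xi$ for the outcome $O$ of any measurement. Fix this index.

For non-empty $j$-sparse sets $I$, let $\nu_j(I)=2^{-q}\Pr[I\subseteq S]$. This measure has total mass at most $1$, and the sets containing $v$ have mass at most $\lambda(v)$. By Lemma~\ref{lem:backlog}(b), it satisfies the hypothesis of Lemma~\ref{lem:measure} with $M=Am_{j-1}$. A \emph{round} applies the measurements for $\nu_1,\dots,\nu_N$ to $N$ fresh copies. Let $O_a$ be the outcomes of the first $a$ rounds, and define
\[
e_j(a)=\sum_I\nu_j(I)\,\E\,\mathrm{Var}(\chi_I(Y)\mid O_a),\qquad
e'_j(a)=\sum_I\nu_j(I)\,\E\,\mathrm{Var}(\chi_I(Y)\mid O_a,V_j).
\]

\paragraph{One more round predicts as well as $V_j$.}
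We claim that for $a<J$,
\begin{equation}\label{eq:erm}
e_j(a+1)\le e'_j(a)+32\xi.
\end{equation}
Given $O_a$, let $\HH$ consist of the functions $h_\kappa(I)=\E[\chi_I(Y)\mid O_a,V_j=\kappa]$, one for each possible value $\kappa$. Then
\[
\ln(2|\HH|)\le2+qm_{j-1}\le2qm_{j-1}=\xi^3M/(q2^q).
\]
Let $\hat g$ be the outcome for $\nu_j$ in round $a+1$. Given $X$, it is independent of $O_a$, so Lemma~\ref{lem:measure} applies to $\HH$. Choose $\hat h\in\HH$ to minimize $\sum_I(\nu_j(I)h(I)^2-2\hat g(I)h(I))$.

Up to a term that does not depend on $h$, this objective differs from the loss $\sum_I\nu_j(I)(h(I)-\chi_I(Y))^2$ by at most twice the maximum in Lemma~\ref{lem:measure}. So the expected loss of $\hat h$ exceeds that of $h_{V_j}$ by at most $32\xi$. The expected loss of $h_{V_j}$ is $e'_j(a)$. The expected loss of $\hat h$ is at least $e_j(a+1)$, because $\hat h$ is determined by $O_{a+1}$. This proves \eqref{eq:erm}.

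\paragraph{Choosing a round and an outcome.}
The sum $\sum_je_j(a)$ lies in $[0,N]$, and each term is non-increasing in $a$. So for some $a<J$, we have $e_j(a)-e_j(a+1)\le\xi$ for all $j$. Put $O=O_a$ and
\[
\Delta_{j,I}=\E[\chi_I(Y)\mid O,V_j]-\E[\chi_I(Y)\mid O].
\]
By the law of total variance and \eqref{eq:erm},
\[
\sum_I\nu_j(I)\,\E\Delta_{j,I}^2=e_j(a)-e'_j(a)\le33\xi.
\]
With probability at least $1/2$, the outcome $o$ of $O$ satisfies $\sum_{j,I}\nu_j(I)\E[\Delta_{j,I}^2\mid O=o]\le66N\xi$. The conditional law of $X$ violates (a) with probability at most $\xi/(1-h_2(1/3))<1/2$. Fix an outcome $o$ that is good in both respects, and condition $X$ on $O=o$. Define
\[
\eps_j(S)^2=\sum_{j\text{-sparse }I\subseteq S}\E[\Delta_{j,I}^2\mid O=o].
\]
Then $\E_S\,\eps_j(S)^2\le\eps^2$, which gives (c).

Finally, let $P\subseteq S$ be $j$-sparse. By Cauchy--Schwarz and Parseval, conditioning on $V_j$ moves the law of $Y_P$ by at most $(\sum_{I\subseteq P}\Delta_{j,I}^2)^{1/2}$. All subsets of $P$ are $j$-sparse, so averaging over $V_j$ gives (b).
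\end{proof}

\subsection{Proof of Theorem~\ref{thm:binary}}

Since $2\sigma L>q-1$, we can choose $\xi$ so small that
\begin{equation}\label{eq:slack}
1-6\eps+L(2\sigma-24\eps)>q.
\end{equation}
If $k<JNn\,h_2(p)/\xi$, then $k=O(n^{1-1/L}\log n)$, as required. Otherwise, take $i$ and $X$ from Lemma~\ref{lem:decouple}. We derive a contradiction.

Write $\Law_\beta$ for laws conditioned on $X_i=\beta$. This event is determined by $V_j$ and has probability at least $1/3$. So for every $j$-sparse $P\subseteq S$, the law $\Law_\beta(V_j,Y_P)$ is within $3\eps_j(S)$ of $\Law_\beta(V_j)\otimes\Law(Y_P)$. The triangle inequality gives two consequences.
\begin{enumerate}
\item[(P1)] $\Law_0(Y_P)$ and $\Law_1(Y_P)$ are within $6\eps_j(S)$.
\item[(P2)] $\Law_1(V_j,Y_P)$ is within $6\eps_j(S)$ of $\Law_1(V_j)\otimes\Law_\beta(Y_P)$, for each $\beta\in\{0,1\}$.
\end{enumerate}

Draw $Y^0\sim\Law_0(Y)$ and $Y^1\sim\Law_1(Y)$ independently. For $j\in[N]$, let $w_j$ equal $Y^1$ on $K_{j-1}$ and $Y^0$ elsewhere. Fix a tree $T$ in the support of the decoder, with query set $S$. Let $G=S\cap K_{j-1}$ and $P=S\setminus K_{j-1}$. On $w_j$ the tree sees $(Y^1_G,Y^0_P)$. By completeness, it always outputs $1$ on $(Y^1_G,Y^1_P)$.

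\paragraph{No backlog.}
If $d_j(S)=0$, then $P$ is $j$-sparse. By (P2), we have $\Pr[T(w_j)=1]\ge1-6\eps_j(S)$.

\paragraph{A backlog of one.}
Suppose that $j\ge2$ and $d_j(S)=1$. Then $P$ is non-empty, and $|P\cap K_{j+r}|\le2r+1$ for $0\le r\le N-j$. So $P$ is $(j-1)$-sparse. Let $u$ be an element of $P$ in the earliest bucket, and let $P^-=P\setminus\{u\}$. Removing $u$ lowers every non-zero count $|P\cap K_{j+r}|$ by one, so $P^-$ is $j$-sparse.

By (P1) at level $j-1$, we may replace $Y^0_P$ with an independent sample from $\Law_1(Y_P)$, at a cost of $6\eps_{j-1}(S)$. Generate this sample by first drawing its part on $P^-$, and then drawing the bit at $u$ from its conditional law. By (P2), we may take the part on $P^-$ to be $Y^1_{P^-}$ itself, at a further cost of $6\eps_j(S)$.

The view is now $(Y^1_G,\widetilde Y_u,Y^1_{P^-})$. Given $Y^1_{P^-}$, the bits $\widetilde Y_u$ and $Y^1_u$ are independent and identically distributed. They are therefore equal with probability at least $1/2$, in which case the tree outputs $1$. Hence
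\[
\Pr[T(w_j)=1]\ge\tfrac12-6\eps_{j-1}(S)-6\eps_j(S).
\]

\paragraph{Summing over the buckets.}
Each $w_j$ is $\delta$-close to $Y^0$. For $2\le j\le N$, soundness and the two cases above give
\[
1-\sigma\ge1-\tfrac12\E_S\min\{d_j(S),2\}-12\eps.
\]
Thus $\E_S\min\{d_j(S),2\}\ge2\sigma-24\eps$. The word $w_1$ is the codeword $Y^0$, on which the decoder never outputs $1$. So $\Pr_S[d_1(S)=0]\le6\eps$. By Lemma~\ref{lem:backlog}(a),
\[
q\ge\sum_{j=1}^N\E_S\min\{d_j(S),2\}\ge1-6\eps+L(2\sigma-24\eps),
\]
contradicting \eqref{eq:slack}.\qed

\end{document}
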